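\documentclass[11pt,twoside,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[totalwidth=14cm,totalheight=20cm,hmarginratio=1:1]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Ad}{\mathrm{Ad}}
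\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Hess}{\mathrm{Hess}\,}

\title{The Auslander conjecture in real rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Auslander conjecture predicts that a group of affine transformations acting properly and cocompactly on $\R^{n}$ is virtually solvable. We prove it in every dimension when the semisimple part of the Zariski closure has real rank at most two. We also prove it for pseudo-orthogonal and pseudo-unitary semisimple parts of any rank, provided that they are far from being split. No assumption is made on the unipotent radical or on the determinant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A subgroup $\Gamma$ of $\Aff(\R^{n})$ is \emph{crystallographic} if it acts properly discontinuously with compact quotient. A conjecture going back to Auslander (\cite{Aus64}) asserts that such a group is virtually solvable. It was proved by Fried and Goldman for $n\leq 3$ (\cite{FG83}), by Tomanov for $n\leq 5$ (\cite{Tom16}), and by Abels, Margulis and Soifer for $n\leq 6$ (\cite{AMS20}). In arbitrary dimension, the natural measure of difficulty is the real rank of the Zariski closure $G$ of $\Gamma$. Goldman and Kamishima treated Lorentzian linear parts (\cite{GK84}), Grunewald and Margulis linear parts in a reductive group of rank one (\cite{GM88}), and Tomanov and Soifer the case where all simple factors of $G$ have rank at most one (\cite{Tom90}, \cite{Soi95}). In rank two, the conjecture is known for linear parts in $\mathrm{O}(n-2,2)$ (\cite{AMS05}).\\

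In this paper we settle the case of rank two. Let $\fs$ be the sum of the non-compact simple ideals of a Levi subalgebra of $G$, and let $S$ be its adjoint group. The conjecture says that $\fs=0$. By a standard reduction, a finite index subgroup of $\Gamma$ projects onto a discrete subgroup $\Lambda$ of $S$, whose cohomological dimension is the dimension of a certain quotient $W$ of the $\fs$-module $\R^{n}$. Hence $\dim W$ is at most the dimension of the symmetric space of $S$. In higher rank many modules satisfy this bound. We will see that $W$ also limits the growth of $\Lambda$. Let $\mu:S\rightarrow\fa^{+}$ be the Cartan projection and set
\[
    Q(v)=\frac{1}{2}\sum_{\omega}|\omega(v)| \ ,
\]
where $\omega$ runs over the restricted weights of $W$, counted with multiplicity.\\
\\
{\bf Theorem A.} \emph{Let $\Gamma$ be a crystallographic group with $\fs\neq0$. There is a constant $C$ such that, for every $v\in\fa^{+}$,}
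\[
    \#\{\gamma\in\Lambda \ | \ \|\mu(\gamma)-v\|\leq 1\}\leq Ce^{Q(v)} \ .
\]

A discrete group that grows slowly cannot have homology in high degree. Comparing the two constraints gives our main result.\\
\\
{\bf Theorem B.} \emph{Let $\Gamma<\Aff(\R^{n})$ be a crystallographic group, with $n$ arbitrary.
\begin{enumerate}[(i)]
    \item If $\fs$ has real rank at most two, then $\Gamma$ is virtually polycyclic.
    \item If $p\geq 3$ and $q>p(p+3)/2$, then $\fs$ is not isomorphic to $\fso(p,q)$, $\fsu(p,q)$ or $\fsp(p,q)$.
\end{enumerate}}
\medskip

The linear part of $\Gamma$ need not be completely reducible or preserve a volume form. In particular, the theorem of Grunewald and Margulis extends to all reductive groups of real rank two, in all their representations. This applies, for instance, to closed complete flat pseudo-K\"ahler manifolds of complex signature $(2,q)$. We do not prove the conjecture in general: our estimates do not exclude, for example, $\fs=\fso(3,4)$.\\

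The proof of Theorem A combines an affine version of the Margulis--Ruelle entropy inequality (\cite{Rue78}) with a construction of free semigroups in the spirit of \cite{AMS95} and \cite{Qui02}. Lyapunov exponents depend only on the composition factors of a representation, which is why the unipotent radical plays no role. The idea of bounding homology through the Hessian of a Poincar\'e series comes from the work of Kapovich (\cite{Kap09}) and of Connell, McReynolds and Wang (\cite{CMW23}). Since we have no control on the injectivity radius, we double the exponent of the series. This produces an exhaustion function to which Morse theory applies.

\subsection*{Outline of the paper} In Section \ref{sec:structure} we recall the construction of $\Lambda$ and $W$. Theorem A is proved in Section \ref{sec:count}. In Section \ref{sec:homology} we deduce from it two upper bounds for the dimension of $W$, which we apply in Section \ref{sec:main} to prove Theorem B.

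\section{The semisimple part of a crystallographic group}\label{sec:structure}
The material of this section is essentially known (see \cite{FG83}, \cite{GM88}, \cite{Tom90}). We include proofs in order to have it in the form that we need.

\subsection{The discrete group $\Lambda$} Let $V=\R^{n}$ and let $\Gamma<\Aff(V)$ be crystallographic. It is finitely generated, and passing to a finite index subgroup does not change $\fs$. We can thus assume that $\Gamma$ is torsion-free, that its real Zariski closure $G$ is Zariski connected, and that $\Gamma$ lies in the identity component $G^{\circ}$ for the usual topology.

Write $G=L\ltimes U$, with $L$ reductive and $U$ unipotent. A reductive group of affine transformations has a fixed point, and we take a fixed point of $L$ as the origin. We regard $\fs$ as an ideal of the Lie algebra of $L$. Let $\pi:G^{\circ}\rightarrow S$ be the projection, and put
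\[
    \Lambda=\pi(\Gamma) \ \ \ \text{and} \ \ \ \Gamma_{0}=\Gamma\cap\ker\pi \ .
\]

\begin{lemma}\label{lm:discrete} The group $\Lambda$ is discrete and Zariski dense in $S$, and $\Gamma_{0}$ is virtually polycyclic.
\end{lemma}
\begin{proof} Zariski density is clear. Let $R$ be the solvable radical of $G^{\circ}$. By a theorem of Auslander (\cite[Theorem 8.24]{Rag72}), the closure of the image of $\Gamma$ in $G^{\circ}/R$ has solvable identity component. Its Lie algebra is normalised by $\Gamma$, so it is an ideal, and it vanishes. Thus this image is discrete. Since $G^{\circ}/R\rightarrow S$ has compact kernel, $\Lambda$ is discrete and $\Gamma\cap R$ has finite index in $\Gamma_{0}$. Finally, discrete subgroups of connected solvable Lie groups are polycyclic (\cite[Chapter III]{Rag72}).
\end{proof}

In particular, $\Gamma$ is virtually polycyclic if $\fs=0$. From now on we assume that $\fs\neq0$ and, passing again to a finite index subgroup, that $\Lambda$ is torsion-free.

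\subsection{The module $W$} Let $H$ be the Zariski closure of $\Gamma_{0}$, let $N$ be the unipotent radical of $H$, and let $\fn$ be the Lie algebra of $N$. Both groups are normal in $G$, so $N\subset U$.

\begin{prop}\label{prop:quotient} The group $U$ acts transitively on $V$, and $N$ acts freely and properly. The quotient $X=V/N$ is a contractible manifold, on which $\Lambda$ acts freely, properly and cocompactly.
\end{prop}
\begin{proof} Orbits of unipotent groups are closed and diffeomorphic to Euclidean spaces. The group $\Gamma$ has cohomological dimension $n$ and acts freely and properly on $G\cdot0=U\cdot0$. Hence this orbit has dimension $n$ and equals $V$.

Write $H=T\ltimes N$ with $T$ reductive, and let $x$ be fixed by $T$, so that $Hx=Nx$. Let $h$ be the Hirsch length of $\Gamma_{0}$, which is also its cohomological dimension. The unipotent radical of the Zariski closure of a polycyclic group has dimension at most the Hirsch length (\cite[Lemma 4.36]{Rag72}). Therefore
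\[
    h\leq\dim Nx\leq\dim N\leq h \ .
\]
It follows that the stabiliser of $x$ in $N$ is trivial. Since $H$ and $N$ are normal and $G$ is transitive, $N$ acts freely everywhere and has the same orbits as $H$. The projection $V\rightarrow X$ is a map between homogeneous spaces of $U$, and so it is a principal $N$-bundle. Its base is the quotient of $U$ by a connected subgroup, hence it is contractible.

Every $N$-orbit has dimension $h$, so $\Gamma_{0}$ acts cocompactly on it. The submersion $\Gamma_{0}\backslash V\rightarrow X$ thus has compact connected fibres, and is proper. Since $\Lambda$ acts properly and cocompactly on $\Gamma_{0}\backslash V$, it does so on $X$. The action is free because $\Lambda$ is torsion-free.
\end{proof}

Let $W$ be the tangent space of $X$ at the image of the origin, and let $d=\dim W$. As $L$-modules,
\begin{equation}\label{eq:split}
    V\cong\fn\oplus W \ .
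\end{equation}
We denote by $\tau:G\rightarrow L\rightarrow \mathrm{GL}(W)$ the resulting representation of $G$. The manifold $\Lambda\backslash X$ is closed, orientable and aspherical, so
\begin{equation}\label{eq:homology}
    H_{d}(\Lambda;\R)\neq0 \ .
\end{equation}

\begin{lemma}\label{lm:one} For every $g\in G$, the map $\tau(g)$ has $1$ as an eigenvalue. In particular, $0$ is a weight of $W\otimes\C$ with respect to a Cartan subalgebra of $\fs\otimes\C$.
\end{lemma}
\begin{proof} The set $\Gamma\setminus\Gamma_{0}$ is Zariski dense in $G$, so we can assume that it contains $g$. Let $g_{s}$ be the semisimple part of $g$. Its fixed set $V'$ is a non-empty affine subspace preserved by $g$. Suppose that $1$ is not an eigenvalue of $\tau(g)$. By (\ref{eq:split}), the centraliser of $g_{s}$ in $N$ has the same dimension as $V'$. It acts freely on $V'$, hence with open orbits, hence transitively. Then $g$ preserves an $N$-orbit, which contradicts Proposition \ref{prop:quotient}.
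\end{proof}

\subsection{The function $Q$} Fix a Cartan decomposition $S=K\exp(\fa^{+})K$, where $\fa^{+}$ is a closed Weyl chamber. Let $Y=S/K$ be the symmetric space, with base point $o$, so that $\dist(o,go)=\|\mu(g)\|$. We write $\mu(go)=\mu(g)$, and we let $\iota$ be the opposition involution, for which $\mu(g^{-1})=\iota\mu(g)$. We set
\[
    r=\dim\fa \ , \ \ \ s=\dim Y \ \ \ \text{and} \ \ \ 2\rho=\sum_{\alpha>0}m_{\alpha}\alpha \ ,
\]
where $m_{\alpha}$ is the multiplicity of the restricted root $\alpha$. For a real number $t$ we write $t^{\pm}=\max(\pm t,0)$.

Let $\fz$ be the Lie algebra of the maximal split central torus of $L$. The Cartan decomposition of $L^{\circ}$ provides a homomorphism $\chi:G^{\circ}\rightarrow\fz$ and an inner product on $W$ for which the singular values of $\tau(g)$ are
\begin{equation}\label{eq:singular}
    e^{\omega(\chi(g)+\mu(\pi(g)))} \ ,
\end{equation}
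where $\omega$ runs over the weights of $\fz\oplus\fa$ on $W$. These weights add up to zero on $\fa$, so $Q=\sum\omega^{+}=\sum\omega^{-}$ on $\fa$. For $g\in S$, the number $e^{Q(\mu(g))}$ is therefore the norm, on the exterior algebra of $W$, of a lift of $g$ to the connected subgroup of $L$ with Lie algebra $\fs$. It follows that
\begin{equation}\label{eq:subadd}
    Q(\mu(gg'))\leq Q(\mu(g))+Q(\mu(g')) \ \ \ \text{and} \ \ \ Q\circ\iota=Q \ .
\end{equation}

\section{Counting orbit points}\label{sec:count}
In this section we prove Theorem A. We first bound the number of generators of a free semigroup by its Lyapunov exponents. We then build such a semigroup out of the elements that we want to count.

\subsection{An entropy inequality} Let $\A\subset\Gamma$ be a finite set. Choose $g_{1},g_{2},\dots$ independently and uniformly in $\A$, and let $w_{k}=g_{k}\cdots g_{1}$. In any representation of $G$, the singular values of $w_{k}$ are almost surely $e^{k\ell_{i}+o(k)}$, where the constants $\ell_{i}$ are the Lyapunov exponents. By Oseledets' theorem there is a random basis whose $i$-th vector grows at the rate $\ell_{i}$. We also recall that the exponents of a representation are those of its composition factors.

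\begin{prop}\label{prop:entropy} Assume that, for every $k$, distinct words of length $k$ in $\A$ have distinct images in $\Lambda$. If $\ell_{1},\dots,\ell_{d}$ are the Lyapunov exponents on $W$, then
\[
    \log\#\A\leq\sum_{i=1}^{d}\ell_{i}^{-} \ .
\]
\end{prop}
\begin{proof} We write $\overline{E}$ for the image in $X$ of a set $E\subset V$, and $B_{t}$ for the closed ball of radius $t$ about the origin. The group $N$ preserves the Lebesgue measure of $V$. Hence there is a measure $\vol_{X}$ on $X$ such that
\[
    \int_{V}F=\int_{X}\Big(\int_{N}F(ux)\,du\Big)d\vol_{X} \ ,
\]
where the Haar measure $du$ is the Lebesgue measure of $\fn$. By (\ref{eq:split}), an element $g\in G$ multiplies $\vol_{X}$ by $|\det\tau(g)|$. A fixed compact neighbourhood of the identity in $N$ sends $B_{t}$ into $B_{Ct}$ for $t\geq1$, so
\begin{equation}\label{eq:ball}
    \vol_{X}(\overline{B_{t}})\leq Ct^{n} \ .
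\end{equation}
Moreover, the supremum of $\|\log u\|$ over all $u\in N$ with $uB_{t}\cap B_{t}\neq\emptyset$ is finite by properness. It is a semi-algebraic function of $t$, and thus there is $D>0$ such that
\begin{equation}\label{eq:poly}
    uB_{t}\cap B_{t}\neq\emptyset \ \Longrightarrow \ \|\log u\|\leq t^{D} \ \ \ \text{for } t\geq2 \ .
\end{equation}

Let $\nu_{i}$ and $\eta_{j}$ be the exponents on $V$ and on $\fn$. By (\ref{eq:split}), $\sum\nu_{i}^{+}-\sum\eta_{j}^{+}=\sum\ell_{i}^{+}$. Consider the linear action on $V\oplus\R$ that induces the affine action on $V\times\{1\}$. Its exponents are the $\nu_{i}$ together with one extra zero. Almost surely, the subspace of vectors with non-positive growth rate is therefore not contained in $V$. This gives a point $x$ of the affine space with $\|w_{k}x\|\leq e^{o(k)}$. Let $e_{1},\dots,e_{n}$ be an Oseledets basis of $V$, and define the parallelepiped
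\[
    P_{k}=x+\sum_{i=1}^{n}\big[0,e^{-k\nu_{i}^{+}}\big]e_{i} \ .
\]
All the $P_{k}$ lie in one ball $B_{R}$, where $R\geq2$ is random. Fix $\varepsilon>0$. For $k$ large, $w_{k}P_{k}\subset B_{e^{\varepsilon k}}$.

Suppose that $y$ and $uy$ belong to $P_{k}$, with $u\in N$. Applying (\ref{eq:poly}) to $u$ and to $w_{k}uw_{k}^{-1}$, we find
\[
    \|\log u\|\leq R^{D} \ \ \ \text{and} \ \ \ \|\Ad(w_{k})\log u\|\leq e^{D\varepsilon k} \ .
\]
In a basis of singular vectors of $\Ad(w_{k})$ on $\fn$, this shows that every $N$-orbit meets $P_{k}$ in a set of Haar measure at most $\exp(-k\sum\eta_{j}^{+}+nD\varepsilon k+o(k))$. Dividing the volume of $P_{k}$ by this bound gives a lower bound for $\vol_{X}(\overline{P_{k}})$. As $|\det\tau(w_{k})|=\exp(k\sum\ell_{i}+o(k))$, we obtain, for $k$ large,
\begin{equation}\label{eq:piece}
    \vol_{X}\big(w_{k}\overline{B_{R}}\cap\overline{B_{e^{\varepsilon k}}}\big)\geq\exp\Big(-k\sum\ell_{i}^{-}-(nD+1)\varepsilon k\Big) \ .
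\end{equation}

We can now choose a deterministic $R$ such that (\ref{eq:piece}) holds with probability at least $1/2$ for all large $k$. It then holds for at least $\frac{1}{2}(\#\A)^{k}$ distinct elements of $\Lambda$. By properness, the $\Lambda$-translates of $\overline{B_{R}}$ have bounded multiplicity. Summing (\ref{eq:piece}) and using (\ref{eq:ball}), we get
\[
    (\#\A)^{k}\exp\Big(-k\sum\ell_{i}^{-}-(nD+1)\varepsilon k\Big)\leq C'e^{n\varepsilon k} \ ,
\]
with $C'$ independent of $k$. The result follows by letting $k\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Ping-pong on the flag manifold} Let $P<S$ be the minimal parabolic subgroup associated with $\fa^{+}$, and let $U^{-}$ be the opposite unipotent subgroup. The orbit $O=U^{-}P/P$ is Zariski open in $S/P$.

\begin{lemma}\label{lm:pingpong} There are a non-empty set $\Delta\subset S/P$, a finite set $F\subset\Lambda$ and a constant $C_{0}$ with the following property. To every $\gamma\in\Lambda$ we can associate $a_{\gamma},b_{\gamma}\in F$ so that
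\begin{enumerate}[(i)]
    \item $a_{\gamma}\gamma b_{\gamma}\Delta\subset\Delta$;
    \item if $\|\mu(\gamma)-\mu(\gamma')\|\leq2$ and $\gamma b_{\gamma}\Delta$ meets $\gamma'b_{\gamma'}\Delta$, then $\dist(\gamma o,\gamma'o)\leq C_{0}$.
\end{enumerate}
\end{lemma}
\begin{proof} Being Zariski dense, $\Lambda$ contains a loxodromic element $g_{0}$ (\cite[Chapter 6]{BQ16}). It has an attracting point $\xi_{0}\in S/P$, whose basin $O_{0}$ is a translate of $O$. Every $\Lambda$-orbit in $S/P$ meets every translate of $O$. By compactness of $K$ and of $S/P$, we can therefore find a finite set $F_{1}\subset\Lambda$, a number $\delta>0$ and compact sets $\Omega\subset U^{-}$ and $\Omega_{0}\subset O_{0}$ such that:
\begin{itemize}
    \item for every $l\in K$ there is $b\in F_{1}$ such that $lb$ maps the $\delta$-ball about $\xi_{0}$ into $\Omega P/P$;
    \item every subset of $S/P$ of diameter at most $\delta$ is mapped into $\Omega_{0}$ by an element of $F_{1}$.
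\end{itemize}
We take $\Omega$ to be the exponential of a ball. For $v\in\fa^{+}$, conjugation by $e^{v}$ is $1$-Lipschitz in exponential coordinates, and maps $\Omega$ into itself.

Write $\gamma=ke^{v}l$ with $k,l\in K$ and $v=\mu(\gamma)$, and let $b_{\gamma}$ be the element associated with $l$. The maps $\gamma b_{\gamma}$ are uniformly Lipschitz near $\xi_{0}$. Hence there is a ball $\Delta$ about $\xi_{0}$, of radius at most $\delta$, such that all the sets $\gamma b_{\gamma}\Delta$ have diameter at most $\delta$. Choose $m$ with $g_{0}^{m}\Omega_{0}\subset\Delta$. Then (i) holds for some $a_{\gamma}\in g_{0}^{m}F_{1}$, and we set $F=F_{1}\cup g_{0}^{m}F_{1}$.

Let us prove (ii). A point of $\gamma b_{\gamma}\Delta$ can be written as $hP$, where $h=ke^{v}ue^{-v}$ and $u\in\Omega$. The element $h$ lies in the compact set $K\Omega$, and $he^{v}o=ke^{v}uo$ is at bounded distance from $\gamma o$. If the same point is written as $h'P$ starting from $\gamma'$, then $h^{-1}h'$ is a bounded element of $P$. Thus $e^{-v}h^{-1}h'e^{v}$ is bounded. Since $\|v-\mu(\gamma')\|\leq2$, the distance between $\gamma o$ and $\gamma'o$ is bounded as well.
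\end{proof}

\subsection{The growth of $\Lambda$} We have no bound for the character $\chi$ in terms of the Cartan projection. We will cancel it on average by using each element together with its inverse.

\begin{proof}[Proof of Theorem A] Let $E=\{\gamma\in\Lambda \ | \ \|\mu(\gamma)-v\|\leq1\}$, which we assume non-empty. In what follows, constants do not depend on $v$. On a definite proportion of $E$, the quadruple $(a_{\gamma},b_{\gamma},a_{\gamma^{-1}},b_{\gamma^{-1}})$ takes a single value $(a,b,a',b')$. Since $\Lambda$ is discrete, for each $\gamma$ there are boundedly many $\gamma'$ with $\dist(\gamma o,\gamma'o)\leq C_{0}$ or $\dist(\gamma^{-1}o,\gamma'^{-1}o)\leq C_{0}$. By Lemma \ref{lm:pingpong}, we can thus find $E'\subset E$ with $\#E'\geq c\,\#E$ such that each of the two families
\[
    (a\gamma b\Delta)_{\gamma\in E'} \ \ \ \text{and} \ \ \ (a'\gamma^{-1}b'\Delta)_{\gamma\in E'}
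\]
consists of pairwise disjoint subsets of $\Delta$.

Fix once and for all a lift to $\Gamma$ of each element of $\Lambda$, denoted by the same letter, and let
\[
    \A=\{a\gamma_{1}b\,a'\gamma_{2}^{-1}b' \ | \ \gamma_{1},\gamma_{2}\in E'\} \ .
\]
Different pairs $(\gamma_{1},\gamma_{2})$ send $\Delta$ to disjoint subsets of $\Delta$. Hence $\#\A=(\#E')^{2}$, and $\A$ satisfies the hypothesis of Proposition \ref{prop:entropy}.

The average $\chi_{\infty}$ of $\chi$ over $\A$ equals $\chi(aba'b')$, which is bounded. Let $v_{\infty}$ be the almost sure limit of $\frac{1}{k}\mu(\pi(w_{k}))$. By (\ref{eq:subadd}), $Q(v_{\infty})\leq2Q(v)+C_{1}$. By (\ref{eq:singular}), the exponents on $W$ are the numbers $\omega(\chi_{\infty}+v_{\infty})$. Proposition \ref{prop:entropy} then gives
\[
    2\log\#E'\leq\sum_{\omega}\omega(\chi_{\infty}+v_{\infty})^{-}\leq2Q(v)+C_{2} \ . \qedhere
\]
\end{proof}

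At the price of a factor two, the count becomes uniform in the point of view.

\begin{cor}\label{cor:uniform} There is a constant $C$ such that, for all $y\in Y$ and $v\in\fa^{+}$,
\[
    \#\{\gamma\in\Lambda \ | \ \|\mu(\gamma^{-1}y)-v\|\leq1\}\leq C(1+\|v\|)^{r}e^{2Q(v)} \ .
\]
\end{cor}
\begin{proof} Write $y=go$ and fix an element $\gamma_{0}$ of this set. For any element $\gamma$ of the set, $\gamma_{0}^{-1}\gamma=(\gamma_{0}^{-1}g)(\gamma^{-1}g)^{-1}$. By (\ref{eq:subadd}), its Cartan projection $v'$ satisfies $Q(v')\leq2Q(v)+C'$, and $\|v'\|\leq2\|v\|+2$. These vectors are covered by $O((1+\|v\|)^{r})$ unit balls centred at some of them. We apply Theorem A to each ball.
\end{proof}

\begin{cor}\label{cor:nontrivial} The action of $\fs$ on $W$ is not trivial.
\end{cor}
\begin{proof} Otherwise $Q=0$. The Cartan projection grows at most linearly with the word length, so $\Lambda$ has polynomial growth by Theorem A. But $\Lambda$ is Zariski dense in $S$, and contains a non-abelian free group by the Tits alternative.
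\end{proof}

\section{Homology of the locally symmetric space}\label{sec:homology}
Let $M=\Lambda\backslash Y$. It is an oriented aspherical manifold of dimension $s$, and $H_{d}(M;\R)\neq0$ by (\ref{eq:homology}). In particular $d\leq s$. The aim of this section is to improve this bound.

\begin{defi} A linear form $\varphi\in\fa^{*}$ is \emph{admissible} if $\langle\varphi,\alpha\rangle\geq0$ for every positive root $\alpha$ and $\varphi\geq2Q$ on $\fa^{+}$. Its \emph{spectrum} is the list of $s$ numbers
\[
    -\|\varphi\|^{2} \ , \ \ \ \ 0 \ \ (r-1 \text{ times}) \ , \ \ \ \ \langle\varphi,\alpha\rangle \ \ (m_{\alpha} \text{ times, for each } \alpha>0) \ .
\]
For $1\leq j\leq s$, we denote by $T_{j}(\varphi)$ the sum of the $j$ smallest terms of the list.
\end{defi}

Notice that $T_{s}(\varphi)=\langle\varphi,2\rho-\varphi\rangle$.

\subsection{An exhaustion function}

\begin{lemma}\label{lm:function} Let $\varphi$ be admissible with $T_{j}(\varphi)>0$. There is a smooth function $\Theta:M\rightarrow(0,\infty)$ such that
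\begin{enumerate}[(i)]
    \item the set $\{\Theta\geq c\}$ is compact for every $c>0$;
    \item $\|\nabla\Theta\|/\Theta$ is bounded;
    \item $\Hess\Theta$ has negative trace on every tangent $j$-plane.
\end{enumerate}
\end{lemma}
\begin{proof} Adding to $\varphi$ a small multiple of $\rho$, we can assume that $\varphi(v)\geq2Q(v)+2\varepsilon\|v\|$ on $\fa^{+}$ for some $\varepsilon>0$. Let $b:Y\rightarrow\R$ be the Busemann function given by $b(ue^{v}o)=-\varphi(v)$, for $v\in\fa$ and $u$ in the unipotent radical of $P$. Its gradient has norm $\|\varphi\|$ and is tangent to the flats $ue^{\fa}o$. Its Hessian vanishes along these flats and equals $\langle\varphi,\alpha\rangle$ in the directions of the root $\alpha$. Therefore the eigenvalues of $\Hess b-db\otimes db$ form the spectrum of $\varphi$. All covariant derivatives of $b$ of positive order are bounded, because $P$ is transitive on $Y$ and preserves $db$.

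Let $b_{k}(y)=b(ky)$ for $k\in K$. For $t>0$ define
\[
    f(y)=\frac{1}{t}\log\int_{K}e^{tb_{k}(y)}dk \ .
\]
If $\mu(y)=v$, there is $k_{0}\in K$ with $k_{0}y=e^{-\iota v}o$, so that $b_{k_{0}}(y)=\varphi(\iota v)$. Killing fields grow at most exponentially. Hence the set of $k$ with $\dist(ky,k_{0}y)\leq1$ has measure at least $e^{-C(1+\|v\|)}$, and
\[
    f(y)\geq\varphi(\iota v)-\|\varphi\|-\frac{C}{t}(1+\|v\|) \ .
\]
We fix $t$ so large that $f(y)\geq2Q(v)+\varepsilon\|v\|-C'$, and we set
\[
    \Theta(y)=\sum_{\gamma\in\Lambda}e^{-f(\gamma^{-1}y)} \ .
\]
Covering $\fa^{+}$ by unit balls and using Corollary \ref{cor:uniform}, we see that the series converges and that $\Theta(y)\leq C''e^{-\varepsilon\,\dist(y,\Lambda o)/2}$. This proves (i). The derivatives of $f$ of each positive order are bounded, so $\Theta$ is smooth and satisfies (ii).

At a point $y$, let $\mathbb{E}$ denote the average over $K$ for the probability measure proportional to $e^{tb_{k}(y)}dk$. Then $df=\mathbb{E}(db_{k})$ and
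\[
    \Hess f-df\otimes df=\mathbb{E}(\Hess b_{k}-db_{k}\otimes db_{k})+(t+1)\,\mathbb{E}\big((db_{k}-df)^{\otimes2}\big) \ .
\]
The last term is positive semi-definite. The trace of a symmetric form on a $j$-plane is at least the sum of its $j$ smallest eigenvalues. Hence $\Hess(e^{-f})=-e^{-f}(\Hess f-df\otimes df)$ has trace at most $-T_{j}(\varphi)e^{-f}$ on every $j$-plane. Summing over $\Lambda$ gives (iii).
\end{proof}

\begin{prop}\label{prop:morse} If $\varphi$ is admissible and $T_{j}(\varphi)>0$, then $d<j$.
\end{prop}
\begin{proof} Every cycle of $M$ lies in a compact domain $\{\Theta\geq c\}$, with $c>0$ a regular value. On this domain we perturb $-\Theta$, away from the boundary, to a Morse function whose Hessian still has positive trace on all $j$-planes. Its critical points have index less than $j$. Thus the domain has no homology in degree at least $j$, and the same holds for $M$.
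\end{proof}

\subsection{Codimension one} In higher rank we gain one more degree. We use Kazhdan's property (T) in the following form (\cite[Theorems 1.6.1 and 2.12.4]{BHV08}): if $S$ is simple of real rank at least two, then every continuous $1$-cocycle with values in a unitary representation of $S$ is a coboundary. The use of this property to control ends is classical.

\begin{prop}\label{prop:kazhdan} Assume that $S$ is simple with $r\geq2$. If $\varphi$ is admissible and $T_{s}(\varphi)>0$, then $d\leq s-2$. This is the case, in particular, if $Q\leq c\rho$ on $\fa^{+}$ for some $0<c<1$.
\end{prop}
\begin{proof} For the last assertion it suffices to take $\varphi=2c\rho$. By Proposition \ref{prop:morse} we have $d<s$. By Poincar\'e duality, we only need to show that $H^{1}_{c}(M;\R)=0$.

We first prove that every unbounded component $E$ of the complement of a smooth compact domain has infinite volume. The function $\Theta$ of Lemma \ref{lm:function} has negative Laplacian. For a regular value $0<t<\min_{\partial E}\Theta$, let $\Phi(t)>0$ be the integral of $\|\nabla\Theta\|$ over $E\cap\{\Theta=t\}$. By the divergence theorem, $\Phi(t)$ increases as $t$ decreases. The coarea formula gives, for $t_{0}$ small,
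\[
    \int_{E\cap\{\Theta<t_{0}\}}\frac{\|\nabla\Theta\|^{2}}{\Theta^{2}}=\int_{0}^{t_{0}}\frac{\Phi(t)}{t^{2}}dt=\infty \ .
\]
The integrand on the left is bounded, so $E$ has infinite volume.

Now let $\beta$ be a closed $1$-form on $M$ with compact support, and let $\Psi:Y\rightarrow\R$ be a primitive of its lift. For $g\in S$, the function
\[
    \sigma(g)(x)=\Psi(xgo)-\Psi(xo)
\]
is well defined and compactly supported on $\Lambda\backslash S$. The map $\sigma$ is a continuous cocycle for the right regular representation on $L^{2}(\Lambda\backslash S)$. By property (T), there is $h\in L^{2}(\Lambda\backslash S)$ with $\sigma(g)(x)=h(xg)-h(x)$. Then $\Psi(xo)-h(x)$ is almost everywhere constant on $S$. Up to an additive constant, $\Psi$ thus descends to a square integrable function on $M$. This function is locally constant outside a compact domain, so it vanishes on the unbounded components of the complement. Hence $\beta$ has a compactly supported primitive.
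\end{proof}

\section{Proof of the main theorem}\label{sec:main}
We will use two known cases of the conjecture.

\begin{teo}[\cite{Tom90}, \cite{Soi95}]\label{thm:rankone} A crystallographic group is virtually solvable if every simple factor of a Levi subgroup of its Zariski closure has real rank at most one.
\end{teo}

\begin{teo}[\cite{AMS05}]\label{thm:AMS} A crystallographic subgroup of $\Aff(\R^{n})$ is virtually solvable if its linear part is contained in $\mathrm{O}(n-2,2)$.
\end{teo}

The second one is needed only for $n=7$. In what follows $\F$ is $\R$, $\C$ or $\Hq$, and $e=\dim_{\R}\F$. Let us first apply Proposition \ref{prop:morse} to the isometry algebras of Hermitian forms over $\F$.

\begin{lemma}\label{lm:hermitian} Let $\fs$ be $\fso(p,q)$, $\fsu(p,q)$ or $\fsp(p,q)$, with $2\leq p<q$. If the $\fs$-module $W$ is the sum of $\kappa\geq1$ copies of $\F^{p+q}$ and a trivial module, then
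\[
    e\kappa(p+q)\leq d\leq p+\frac{ep(p-1)}{2}+2e\kappa p \ .
\]
\end{lemma}
\begin{proof} The first inequality is clear. In orthonormal coordinates, $\fa^{+}=\{\lambda_{1}\geq\dots\geq\lambda_{p}\geq0\}$. The positive roots are $\lambda_{i}\pm\lambda_{j}$ for $i<j$, $\lambda_{i}$ and $2\lambda_{i}$, with multiplicities $e$, $e(q-p)$ and $e-1$. The form
\[
    \varphi=2Q=2e\kappa(\lambda_{1}+\dots+\lambda_{p})
\]
is admissible. Its spectrum has $z=p+ep(p-1)/2$ non-positive terms, whose sum is $-(2e\kappa)^{2}p$. Every other term is at least $2e\kappa$. Hence $T_{j}(\varphi)>0$ whenever $z+2e\kappa p<j\leq s$, and we conclude by Proposition \ref{prop:morse} and the bound $d\leq s$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem B] (i) By Lemma \ref{lm:discrete} and Theorem \ref{thm:rankone}, we have to show that $\fs$ cannot be simple of real rank two. The following table lists these algebras, together with their non-trivial irreducible real modules of dimension at most $s$. It is read off from the classification of simple real Lie algebras and their representations (see the tables in \cite{OV90}). Recall that a representation of complex or quaternionic type gives a real module of twice its complex dimension.
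\[
\begin{array}{l|c|l}
    \fs & s & \text{modules} \\ \hline
    \fsl(3,\F) & 3e+2 & \F^{3} \text{ and its dual} \\
    \fso(2,3) & 6 & \R^{4}, \ \R^{5} \\
    \fso(5,\C) & 10 & \C^{4}, \ \C^{5} \\
    \fso(2,4) & 8 & \R^{6}, \ \C^{4} \\
    \fso(2,q), \ q\geq5 & 2q & \R^{q+2} \\
    \fsu(2,q), \ q\geq3 & 4q & \C^{q+2} \\
    \fsp(2,q), \ q\geq2 & 8q & \Hq^{q+2} \\
    \fso^{*}(10) & 20 & \Hq^{5} \\
    \mathfrak{g}_{2(2)} & 8 & \R^{7} \\
    \mathfrak{g}_{2}(\C) & 14 & \C^{7} \\
    \mathfrak{e}_{6(-26)}, \ \mathfrak{e}_{6(-14)} & 26, \ 32 & \text{none}
\end{array}
\]
Every module in the table has dimension greater than $s/2$. Since $d\leq s$, Corollary \ref{cor:nontrivial} shows that $W$ is the sum of exactly one of them, which we call $W_{0}$, and a trivial $\fs$-module. The trivial summand does not contribute to $Q$.

Among these modules, $0$ is a weight for a complex Cartan subalgebra only in the standard modules of the odd orthogonal algebras and in those of type $\mathfrak{g}_{2}$. For all the others, Lemma \ref{lm:one} implies that
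\begin{equation}\label{eq:strict}
    d>\dim W_{0} \ .
\end{equation}
We distinguish four cases.\\

\noindent\emph{Case 1: $\fso(2,4)$ on $\C^{4}$, $\fsp(2,2)$ and $\fso^{*}(10)$.} Here $\dim W_{0}=s\geq d$, which contradicts (\ref{eq:strict}).\\

\noindent\emph{Case 2: the other modules with $\dim W_{0}\geq s-2$.} We claim that Proposition \ref{prop:kazhdan} applies. We use the coordinates $\lambda_{1}\geq\lambda_{2}\geq\lambda_{3}$ with zero sum in type $A_{2}$, and $\lambda_{1}\geq\lambda_{2}\geq0$ in types $B_{2}$ and $BC_{2}$. In type $G_{2}$ we use the short and long simple roots $\alpha_{1},\alpha_{2}$. On $\fa^{+}$ we have $Q\leq c\rho$ with the following values.
\[
\begin{array}{l|c|c|c|c}
    \fs & W_{0} & Q & \rho & c \\ \hline
    \fsl(3,\F) & \F^{3} \text{ or dual} & e\max(\lambda_{1},-\lambda_{3}) & e(\lambda_{1}-\lambda_{3}) & 2/3 \\
    \fso(2,3), \ \fso(5,\C) & \F^{4} & e\lambda_{1} & e(3\lambda_{1}+\lambda_{2})/2 & 2/3 \\
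    \fso(2,4) & \R^{6} & \lambda_{1}+\lambda_{2} & 2\lambda_{1}+\lambda_{2} & 2/3 \\
    \fsu(2,3) & \C^{5} & 2\lambda_{1}+2\lambda_{2} & 4\lambda_{1}+2\lambda_{2} & 2/3 \\
    \mathfrak{g}_{2(2)}, \ \mathfrak{g}_{2}(\C) & \F^{7} & e(4\alpha_{1}+2\alpha_{2}) & e(5\alpha_{1}+3\alpha_{2}) & 4/5
\end{array}
\]
There remain $\fso(2,3)$ and $\fso(5,\C)$ acting on $\F^{5}$, where $Q=e(\lambda_{1}+\lambda_{2})$. The form $\varphi=e(5\lambda_{1}+3\lambda_{2})/2$ is admissible, and
\[
    T_{s}(\varphi)=\langle\varphi,2\rho\rangle-\|\varphi\|^{2}=9e^{2}-\frac{17}{2}e^{2}>0 \ .
\]
This proves the claim, so $d\leq s-2$. For the orthogonal modules $\F^{5}$ and for $\F^{7}$ this is impossible, because $\dim W_{0}\geq s-1$. For the other modules $\dim W_{0}=s-2$, and we contradict (\ref{eq:strict}).\\

\noindent\emph{Case 3: $\fsu(2,q)$ with $q\geq4$, and $\fsp(2,q)$ with $q\geq3$.} For $\fsu(2,q)$, Lemma \ref{lm:hermitian} gives $d\leq12\leq\dim W_{0}$. For $\fsp(2,q)$ with $q\geq4$, it gives $d\leq22<\dim W_{0}$. For $\fsp(2,3)$, the spectrum of $\varphi=8(\lambda_{1}+\lambda_{2})$ consists of $-128$, $0$, $8$ and $16$, with multiplicities $1$, $5$, $8$ and $10$. Then $T_{21}(\varphi)=48$, and $d\leq20=\dim W_{0}$ by Proposition \ref{prop:morse}. Each of these bounds contradicts (\ref{eq:strict}).\\

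\noindent\emph{Case 4: $\fso(2,q)$ with $q\geq5$.} Lemma \ref{lm:hermitian} gives $q+2\leq d\leq7$. Thus $q=5$ and $W=\R^{7}$ is irreducible. Write $X=U/U_{1}$, so that $W=\fu/\fu_{1}$. Since $\fu$ is nilpotent, the $L$-submodule $\fu_{1}+[\fu,\fu]$ is proper, and by irreducibility it equals $\fu_{1}$. Hence $U_{1}$ is normal with abelian quotient. This identifies $X$ with the affine space $W$, on which $G$ acts with linear part $\tau$.

The connected group $\tau(G^{\circ})$ contains and normalises $\mathrm{SO}(2,5)^{\circ}$, so it lies in $\R_{>0}\cdot\mathrm{SO}(2,5)^{\circ}$. By Lemma \ref{lm:one} it contains no non-trivial scalar, and therefore it equals $\mathrm{SO}(2,5)^{\circ}$. By Proposition \ref{prop:quotient} and Theorem \ref{thm:AMS}, the group $\Lambda$ is virtually solvable. This contradicts its Zariski density and completes the proof of (i).\\

(ii) Suppose that $\fs$ is one of these algebras. Put $m=p+q\geq13$, and recall that $s=epq$. A non-trivial irreducible real module other than $\F^{m}$ has dimension at least
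\[
    \min\Big(\frac{m(m-1)}{2},\,2^{\lfloor(m-1)/2\rfloor}\Big) \ , \ \ \ \ \frac{m(m-1)}{2} \ \ \ \ \text{or} \ \ \ \ 2m^{2}-m-1 \ ,
\]
for $\F=\R$, $\C$ or $\Hq$ respectively. Each of these numbers exceeds $s$. For the first and the third we use $pq\leq m^{2}/4$, and for the second we use $(q-p)^{2}>m$. Since $d\leq s$, Corollary \ref{cor:nontrivial} shows that $W$ is the sum of $\kappa\geq1$ copies of $\F^{m}$ and a trivial module. Lemma \ref{lm:hermitian} now gives
\[
    e(q-p)\leq e\kappa(q-p)\leq p+\frac{ep(p-1)}{2}\leq\frac{ep(p+1)}{2} \ .
\]
Hence $q\leq p(p+3)/2$, contrary to our assumption.
\end{proof}

\end{document}
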